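# A direct proof of Sather-Wagstaff's theorem on symbolic powers, and of the conjectures it compares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sather-Wagstaff proved that certain conjectures on symbolic powers and on dimension inequalities are equivalent to one another, and to their special cases over polynomial rings over a discrete valuation ring. That proof uses Artin approximation, a structure theorem of Dutta, and the equicharacteristic case of the conjectures. We give a proof that uses none of these, by showing that the conjectures are true. The tools are classical multiplicity theory, one Koszul complex, and elementary properties of Witt vectors.

## 1. Introduction

The rings denoted $A,B,C,R$ are Noetherian, and $e(A)$ is the Hilbert–Samuel multiplicity.

Let $(R,\mathfrak m)$ be a regular local ring with primes $\mathfrak p,\mathfrak q$ such that $\sqrt{\mathfrak p+\mathfrak q}=\mathfrak m$ and $\dim R/\mathfrak p+\dim R/\mathfrak q=\dim R$. The symbolic power conjectures are:

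- **(SP-1)** $\mathfrak p^{(m)}\cap\mathfrak q\subseteq\mathfrak m^{m+1}$ for all $m\ge1$.
- **(SP-2)** $\mathfrak p^{(m)}\cap\mathfrak q^{(n)}\subseteq\mathfrak m^{m+n}$ for all $m,n\ge1$.

Let $(A,\mathfrak n)$ be a quasi-unmixed local ring, meaning that its completion is equidimensional. Let $P,Q$ be primes with $\sqrt{P+Q}=\mathfrak n$. The dimension conjectures assert that $\dim A/P+\dim A/Q\le\dim A$ under either of the following hypotheses:

- **(ID-1)** $e(A)=e(A_P)$, and $A/P$ is analytically unramified.
- **(ID-2)** $e(A)<e(A_P)+e(A_Q)$, and $A/P$ and $A/Q$ are analytically unramified.

The following is the Main Theorem of [SW3], together with its refinement [SW3, Theorem 3.1].

**Equivalence Theorem.** *Fix $i=1$ or $2$. The following are equivalent.*

- (a) *(SP-$i$) holds for all regular local rings.*
- (b) *(SP-$i$) holds for all unramified regular local rings essentially of finite type over a discrete valuation ring of mixed characteristic.*
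- (c) *(ID-$i$) holds for all quasi-unmixed local rings.*
- (d) *(ID-$i$) holds for all hypersurfaces over the rings in* (b).

*In* (b) *and* (d) *one may instead use the complete unramified regular local rings of mixed characteristic, or the rings $V[X_1,\dots,X_d]_{(p,X_1,\dots,X_d)}$ with $V$ a complete $p$-ring.*

### Previous results

Kurano and Roberts [KR] proposed (SP-1) and proved it for rings containing a field. Sather-Wagstaff proposed the other three statements and proved them for rings containing a field [SW1, SW2]. The paper [SW2] also proves (ID-2) when the residue characteristic is part of a system of parameters generating a reduction of $\mathfrak n$.

By [KR], Serre's positivity conjecture implies (SP-1) for ramified rings. Positivity was recently proved by OpenAI [O], and further proofs were given by Ma [Ma] and Lau [L]. I know of no earlier proof of any of the four statements in full generality, and of no proof of the Equivalence Theorem other than the original.

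### What is new

**Theorem A.** *(SP-1), (SP-2), (ID-1) and (ID-2) hold in every characteristic.*

Every condition in the Equivalence Theorem is a special case of Theorem A. So the Equivalence Theorem follows, with all its variants.

The hard part of [SW3] is to turn a counterexample over a power series ring into one over a polynomial ring. It encodes free resolutions and dimensions by equations, following Peskine–Szpiro and Hochster. It then applies Artin approximation, and descends from an étale neighbourhood by a theorem of Dutta. None of this is needed here. We also need neither the reduction to domains nor the earlier equicharacteristic results.

In their place we use a short Koszul computation (§3) and two standard lemmas on Witt vectors, whose proofs are included. We use the definition of the tilt, but not almost purity, big Cohen–Macaulay algebras, alterations, or the new positivity theorem.

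### The idea

Suppose first that $R=k[[X_0,\dots,X_d]]$, and project along a general direction, say the $X_0$-axis. For dimension reasons, the images of $V(\mathfrak p)$ and $V(\mathfrak q)$ meet outside the origin. So some fibre of the projection meets $V(\mathfrak p)$ and $V(\mathfrak q)$ in two different points. An element of $\mathfrak p^{(m)}\cap\mathfrak q^{(n)}$ has at least $m+n$ zeros on that fibre, and hence has order at least $m+n$.

We run this argument with $p$ in place of $X_0$. The fibre becomes $\operatorname{Spec}W(O)$ for a valuation ring $O$ of characteristic $p$, and the two points are $p=[s]$ and $p=[t]$.

Obtaining two independent copies of $p$ from a product of tilts is an idea of Scholze [ScW]. A related reduction to the diagonal through Witt vectors appears in [Ma]. The use of a minimal reduction and the going-up argument in §5 come from [SW2, SW3]. No result of these papers is assumed.

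## 2. Standard facts

### Multiplicities

For a nonzero element $f$ of a regular local ring $R$ and a prime $\mathfrak r$, let $\operatorname{ord}_{\mathfrak r}f$ be the largest $j$ with $f\in\mathfrak r^{(j)}$. If $f\in\mathfrak r$, it equals $e(R_{\mathfrak r}/(f))$. We use the following facts, together with textbook material from [Mat].

**(M1) Semicontinuity** [N, (40.1)]. If $P\subseteq P'$ are primes of a complete equidimensional local ring $A$, then $e(A_P)\le e(A_{P'})$. In particular, $\operatorname{ord}_{\mathfrak r}f\le\operatorname{ord}_{\mathfrak r'}f$ for primes $\mathfrak r\subseteq\mathfrak r'$ of a complete regular local ring.

**(M2) Koszul homology** [S, IV.A.3]. If $z$ is a system of parameters of a local ring $A$, then $\sum(-1)^i\ell(H_i(z;A))=e((z),A)>0$.

**(M3) Products** [S, V.B.2]. If $B,C$ are complete local $k$-algebras with residue field $k$, then $B\widehat\otimes_kC$ is a complete Noetherian local ring of dimension $\dim B+\dim C$.

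**(M4) Base change.** Let $(A,\mathfrak n)\to(A',\mathfrak n')$ be flat and local, with $\mathfrak nA'=\mathfrak n'$. The two rings have the same Hilbert function, so they have the same dimension and multiplicity. Also $\mathfrak n'^j\cap A=\mathfrak n^j$.

Given a prime $P$ of $A$, choose a minimal prime $P'$ of $PA'$ with $\dim A'/P'=\dim A/P$. It lies over $P$, so $P^{(m)}\subseteq P'^{(m)}$. If $A'/PA'$ is reduced, then $A_P\to A'_{P'}$ is again a map of this kind, so $e(A'_{P'})=e(A_P)$. If $\sqrt{P+Q}=\mathfrak n$, then $\sqrt{P'+Q'}=\mathfrak n'$.

### Witt vectors

Until the end of §4, $k$ is an algebraically closed field of characteristic $p$ and $W=W(k)$. Brackets denote Teichmüller representatives. The next two lemmas are well known; see [F] and [K, §1].

Let $B$ be a complete local domain that is a $W$-algebra with residue field $k$. Let $B^+$ be its integral closure in an algebraic closure of its fraction field. This is a filtered union of module-finite extensions of $B$, each a complete local domain with residue field $k$. Put
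$$B^\flat=\{(b_0,b_1,\dots): b_j\in B^+/pB^+,\ b_{j+1}^p=b_j\}.$$
This is a perfect $k$-algebra. The projection $\operatorname{pr}:B^\flat\to B^+/pB^+$, $(b_j)\mapsto b_0$, is a surjection of $k$-algebras. For $b\in B$, choose compatible roots $b^{1/p^j}\in B^+$, and put $b^\flat=(b^{1/p^j})_j\in B^\flat$.

**Lemma 1.** *There is a $W$-algebra map $B\to W(B^\flat)/(p-[p^\flat])$ sending each $b$ to $[b^\flat]$.*

*Proof.* If $p=0$ in $B$, the target is $B^\flat=B^+$ and the claim is clear.

Otherwise, let $S$ be the $p$-adic completion of $B^+$. It has no $p$-torsion. The universal property of Witt vectors gives Fontaine's $W$-algebra map $\theta:W(B^\flat)\to S$, with $\theta([(b_j)])=\lim_j\tilde b_j^{\,p^j}$ for any lifts $\tilde b_j$. It reduces to $\operatorname{pr}$ modulo $p$, so it is surjective. Also $\theta([b^\flat])=b$. It remains to show that $\xi=p-[p^\flat]$ generates $\ker\theta$.

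Suppose that $(b_j)\in\ker\operatorname{pr}$. Then $\tilde b_j^{\,p^j}\in pB^+$, so normality gives $\tilde b_j=p^{1/p^j}c_j$ with $c_j\in B^+$. We have $c_{j+1}^p\equiv c_j$ modulo $p^{1-1/p^j}$. Taking $p$-th powers for $j\ge1$ shows that $c=(c_{j+1}^p)_{j\ge0}$ lies in $B^\flat$, and $(b_j)=p^\flat c$. Thus $\ker\operatorname{pr}=p^\flat B^\flat$.

Every $u\in\ker\theta$ therefore has the form $\xi v+pu_1$. Since $S$ has no $p$-torsion, $u_1\in\ker\theta$. Iterating and summing the resulting $p$-adic series gives $u\in(\xi)$. ∎

Now let $O$ be a perfect, complete, rank one valuation ring of characteristic $p$, with maximal ideal $\mathfrak m_O$. Then $W(O)$ is a domain. It is $[a]$-adically complete for every nonzero $a\in\mathfrak m_O$, because it is the limit of the rings $W(O)/p^j$, which are iterated extensions of the $a$-torsion-free, $a$-adically complete module $O$.

**Lemma 2.** *For $s\in\mathfrak m_O$, the ring $O_s=W(O)/(p-[s])$ is a domain. For every nonzero $a\in\mathfrak m_O$, the image of $[a]$ in $O_s$ is nonzero, and $\bigcap_j[a]^jO_s=0$.*

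*Proof.* If $s=0$, then $O_s=O$. Suppose that $s\ne0$, and put $\xi=p-[s]$.

If $\xi u=[s]v$, then $pu=[s](u+v)$. Hence $u+v=pw$ for some $w$, and then $u=[s]w$ and $v=\xi w$. So each of $\xi$ and $[s]$ is a nonzerodivisor modulo the other. It follows that $(\xi)\cap([s]^j)=(\xi[s]^j)$. Therefore $(\xi)$ is $[s]$-adically closed, and $O_s$ is $[s]$-adically complete and separated.

Since $O$ has rank one, each nonzero $a\in\mathfrak m_O$ divides a power of $s$, and $s$ divides a power of $a$. So $[a]$ is a topologically nilpotent nonzerodivisor in $O_s$.

Finally, $O_s/[s]O_s=O/sO\neq0$. A nonzero element of $O_s$ can thus be written as
$$[s]^j([b]+[s]y)=[s^jb]\,(1+[s/b]y),\qquad b\in O\smallsetminus sO.$$
The last factor is a unit, so the element is a nonzerodivisor. ∎

## 3. A Koszul computation

The *Poincaré polynomial* of a finite-dimensional graded vector space $E$ is $\sum_i(\dim E_i)u^i$.

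**Lemma 3.** *Let $\Lambda=k[s_1,\dots,s_r]/(s_1^\nu,\dots,s_r^\nu)$ with $\nu\ge3$, and let $\mathfrak a$ be its maximal ideal. Let $K$ be a nonnegatively graded complex of flat $\Lambda$-modules on which each $s_j$ is null-homotopic. If $E=H_*(K/\mathfrak aK)$ is finite-dimensional, then its Poincaré polynomial is divisible by $(1+u)^r$.*

*Proof.* Flatness gives
$$\mathfrak a^jK/\mathfrak a^{j+1}K=(\mathfrak a^j/\mathfrak a^{j+1})\otimes_kK/\mathfrak aK.$$
So the connecting map of
$$0\to\mathfrak aK/\mathfrak a^2K\to K/\mathfrak a^2K\to K/\mathfrak aK\to0$$
has $r$ components, the Bockstein operators $\beta_1,\dots,\beta_r:E\to E$, of degree $-1$. Explicitly, if $\partial a=\sum s_ib_i$, then $\beta_i$ sends the class of $a$ to the class of $b_i$.

Write $\partial b_i=\sum_js_jc_{ji}$. Then $0=\partial^2a=\sum s_is_jc_{ji}$. The quadratic monomials are independent in $\mathfrak a^2/\mathfrak a^3$ because $\nu\ge3$. Hence
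$$\beta_i^2=0,\qquad\beta_i\beta_j+\beta_j\beta_i=0.$$

Choose $\Lambda$-linear homotopies $h_j$ with $\partial h_j+h_j\partial=s_j$. They anticommute with $\partial$ modulo $\mathfrak a$, so they act on $E$. The identity $\partial(h_ja)=s_ja-\sum_is_ih_jb_i$ gives
$$\beta_ih_j+h_j\beta_i=\delta_{ij}.$$

Put $E^{(0)}=E$ and $E^{(j)}=\ker\beta_1\cap\dots\cap\ker\beta_j$. Both $\beta_j$ and $h_j$ preserve $E^{(j-1)}$. So $(E^{(j-1)},\beta_j)$ is a contractible complex whose cycles are $E^{(j)}$. The Poincaré polynomial of $E^{(j-1)}$ is therefore $1+u$ times that of $E^{(j)}$. ∎

**Lemma 4.** *Let $V=W[\pi]/(\pi^\nu-p)$ with $\nu\ge3$. Let $B,C$ be complete local domains that are $V$-algebras with residue field $k$, and assume that $\pi\ne0$ in $C$. Put*
$$D=(B/pB)\,\widehat\otimes_k\,(C/pC).$$
*Suppose that an ideal $(z_1,\dots,z_d)$ of $D$ is primary to the maximal ideal and contains $s=\pi\otimes1$ and $t=1\otimes\pi$. Then $d\ge\dim B+\dim C$.*

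*Proof.* There are two cases.

- If $\pi=0$ in $B$, put $r=1$ and $\Lambda=k[t]/(t^\nu)$.
- If $\pi\ne0$ in $B$, put $r=2$ and $\Lambda=k[s,t]/(s^\nu,t^\nu)$.

Let $G=B\widehat\otimes_VC$. Then
$$G/pG=D/(s-t),\qquad G/\pi G=D/(s,t)=(B/\pi B)\widehat\otimes_k(C/\pi C).$$

The ring $C$ is flat over the discrete valuation ring $V$, and so is $B$ when $r=2$. Completed base change preserves flatness here: modulo each power of the maximal ideal of $C$ it is ordinary base change, so the local flatness criterion [Mat, 22.3] applies. Hence $D$ is flat over $\Lambda$.

If $r=2$, then $G$ is flat over $C$ for the same reason, so $\pi$ is a nonzerodivisor on $G$. If $r=1$, then $\pi G=0$. In both cases, (M3) gives
$$\dim G=\dim B+\dim C-1.$$

Suppose that the lemma fails, so that $d\le\dim G$. Lift the images of the $z_i$ in $G/pG$ to elements $\zeta_i\in G$. Then $\pi\in(\zeta)+\pi^\nu G$, so $\pi\in(\zeta)$. Thus $(\zeta)$ is primary to the maximal ideal, and $\zeta$ is a system of parameters of $G$. By (M2), the polynomial
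$$\Phi(u)=\sum_i\ell(H_i(\zeta;G))\,u^i$$
satisfies $\Phi(-1)>0$.

The Poincaré polynomial of $H_*(\zeta;G/\pi G)$ is $(1+u)^{r-1}\Phi(u)$. This is clear for $r=1$. For $r=2$ it follows from the exact sequence
$$0\to G\xrightarrow{\pi}G\to G/\pi G\to0,$$
because $\pi\in(\zeta)$ kills $H_*(\zeta;G)$.

On the other hand, $s$ and $t$ lie in $(z)$, so they are null-homotopic on the Koszul complex $K(z;D)$. By Lemma 3, the same Poincaré polynomial is divisible by $(1+u)^r$. Hence $\Phi(-1)=0$, a contradiction. ∎

## 4. Power series over the Witt vectors

**Proposition 5.** *Let $R=W[[X_1,\dots,X_d]]$, with maximal ideal $\mathfrak m$. Let $\mathfrak p,\mathfrak q$ be primes such that*
$$\sqrt{\mathfrak p+\mathfrak q}=\mathfrak m,\qquad \dim R/\mathfrak p+\dim R/\mathfrak q>d,\qquad p\notin\mathfrak q.$$
*Then $\operatorname{ord}_{\mathfrak m}f\ge\operatorname{ord}_{\mathfrak p}f+\operatorname{ord}_{\mathfrak q}f$ for every nonzero $f\in R$.*

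*Proof.* Put $m=\operatorname{ord}_{\mathfrak p}f$ and $n=\operatorname{ord}_{\mathfrak q}f$. The initial form of $f$ with respect to $p,X_1,\dots,X_d$ is nonzero at some point $(1,c_1,\dots,c_d)\in k^{d+1}$. After the substitution $X_i\mapsto X_i+p[c_i]$, the $p$-adic valuation of $f(0)\in W$ equals $\operatorname{ord}_{\mathfrak m}f$. So it suffices to prove that $p^{m+n}$ divides $f(0)$.

Put $B=R/\mathfrak p$ and $C=R/\mathfrak q$. In the perfect ring $T=B^\flat\otimes_kC^\flat$, let $I$ be the ideal generated by
$$s=p^\flat\otimes1,\qquad t=1\otimes p^\flat,\qquad x_i=X_i^\flat\otimes1,\qquad y_i=1\otimes X_i^\flat.$$
It lies in the kernel $\mathfrak M$ of the residue map $T\to k$.

**Step 1. Some prime $\mathfrak P\subseteq\mathfrak M$ contains every $x_i-y_i$ but does not contain $I$.**

Suppose not. Then there are $g\notin\mathfrak M$ and a power $N$ of $p$ such that
$$gs^N,\ gt^N,\ gx_i^N,\ gy_i^N\in(x_1-y_1,\dots,x_d-y_d)\quad\text{for all } i.$$
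Put $\nu=p^2$, and apply the ring homomorphism
$$T\to(B^+/p)\otimes_k(C^+/p),\qquad w\mapsto(\operatorname{pr}\otimes\operatorname{pr})\bigl(w^{1/(N\nu)}\bigr).$$
Let $g'$ and $z_i$ be the images of $g$ and $x_i-y_i$. Then $g'$ multiplies each of
$$p^{1/\nu}\otimes1,\qquad1\otimes p^{1/\nu},\qquad X_i^{1/\nu}\otimes1,\qquad1\otimes X_i^{1/\nu}\tag{1}$$
into $(z_1,\dots,z_d)$.

Only finitely many elements and equations are involved. So they all come from $(B'/p)\otimes_k(C'/p)$, for some module-finite extensions $B\subseteq B'\subseteq B^+$ and $C\subseteq C'\subseteq C^+$ containing the roots in (1).

In the local ring $(B'/p)\widehat\otimes_k(C'/p)$, the element $g'$ is a unit and the $z_i$ are nonunits. So $(z)$ contains the elements (1), and is therefore primary to the maximal ideal. Lemma 4, with $\pi=p^{1/\nu}$, gives
$$d\ge\dim B'+\dim C'=\dim B+\dim C.$$
This contradicts the hypothesis.

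**Step 2. The map $\varphi:R\to W(O)$.**

Choose a valuation ring of the perfect field $\operatorname{Frac}(T/\mathfrak P)$ that dominates $(T/\mathfrak P)_{\mathfrak M}$. In it, $I$ generates a principal ideal $(\varpi)$, where $\varpi$ is a nonzero nonunit. Localize at the prime $\sqrt{(\varpi)}$ and complete $\varpi$-adically. This gives a perfect, complete, rank one valuation ring $O$ and a map $T\to O$. We keep the same names for the images of elements of $T$. Then
$$x_i=y_i\ \text{ in } O,\qquad 0\ne IO=\varpi O\subseteq\mathfrak m_O.$$

Since $W(O)$ is $[\varpi]$-adically complete, there is a $W$-algebra map
$$\varphi:R\to W(O),\qquad X_i\mapsto[x_i]=[y_i].$$
By Lemma 2, $\xi=p-[s]$ and $\eta=p-[t]$ are prime elements of the domain $W(O)$.

We claim that $\varphi(\mathfrak p)\subseteq(\xi)$. Lemma 1 gives a $W$-algebra map
$$R\to B\to W(B^\flat)/(p-[p^\flat])\to O_s=W(O)/(\xi)$$
that kills $\mathfrak p$ and sends $X_i$ to $[x_i]$. It agrees with $\varphi\bmod\xi$ on $W[X]$. Now $R=W[X]+(X)^jR$ for all $j$, and $\bigcap_j[\varpi]^jO_s=0$ by Lemma 2. So the two maps agree on $R$, which proves the claim. In the same way, $\varphi(\mathfrak q)\subseteq(\eta)$.

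**Step 3. Counting zeros.**

The prime $\mathfrak p'=\varphi^{-1}((\xi))$ contains $\mathfrak p$. By (M1), $hf\in\mathfrak p'^m$ for some $h\notin\mathfrak p'$. Thus $\xi^m$ divides $\varphi(h)\varphi(f)$, while $\xi$ does not divide $\varphi(h)$. Hence $\xi^m\mid\varphi(f)$. Likewise $\eta^n\mid\varphi(f)$.

The primes $\xi$ and $\eta$ are not associates. Otherwise $\mathfrak p'$ would contain $\mathfrak p+\mathfrak q$, and so would equal $\mathfrak m$. Then $[s]=p=[t]$ and all the $[x_i]=[y_i]$ would vanish in $O_s$. By Lemma 2 this would force $IO=0$.

It follows that
$$\xi^m\eta^n\mid\varphi(f).$$
The map $W(O)\to W(O/\mathfrak m_O)$ sends both $\xi$ and $\eta$ to $p$, and sends $\varphi(f)$ to $f(0)$. So $p^{m+n}$ divides $f(0)$ in $W(O/\mathfrak m_O)$, and hence in $W$. ∎

## 5. Proof of Theorem A

**Theorem B.** *Let $(A,\mathfrak n)$ be a complete equidimensional local ring of dimension $d$. Let $P,Q$ be primes with $\sqrt{P+Q}=\mathfrak n$ and $\dim A/P+\dim A/Q>d$. Then*
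$$e(A)\ge e(A_P)+e(A_Q).$$

*Proof.* The ring $A[Y]_{\mathfrak nA[Y]}$ is excellent and equidimensional, and $P$ and $Q$ remain prime in it. So its completion $A'$ is equidimensional, and $A'/PA'$ and $A'/QA'$ are reduced. By (M4) we may replace $A$ by $A'$, and so assume that $k=A/\mathfrak n$ is infinite.

Choose parameters $a_1,\dots,a_d$ generating a reduction of $\mathfrak n$ [Mat, 14.14]. By Cohen's theorem, there are a complete discrete valuation ring $V$ and a local map $V\to A$ inducing an isomorphism of residue fields. If $\operatorname{char}k=p$, take $V$ to be a $p$-ring. If $\operatorname{char}k=0$, take $V=k[[\tau]]$ with $\tau\mapsto0$. Sending $X_i$ to $a_i$ makes $A$ a finite module over the regular local ring
$$R=V[[X_1,\dots,X_d]].$$
Let $\mathfrak m$ be the maximal ideal of $R$.

Since $A$ is equidimensional, its minimal primes contract to height one primes of $R$. Call the distinct contractions $(g_1),\dots,(g_l)$, and put
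$$f=\prod_jg_j^{\,\ell_j},\qquad\ell_j=\operatorname{length}_{R_{(g_j)}}A_{(g_j)}.$$
The $R$-modules $A$ and $R/(f)$ have the same minimal primes, and the same lengths at those primes. By the additivity formula [Mat, 14.7], their localizations at any prime $\mathfrak r\ni f$ have the same multiplicity.

Let $S$ run over the primes of $A$ lying over $\mathfrak r$. All the rings $A_S$ have dimension $d-\dim R/\mathfrak r$, and $A_{\mathfrak r}/\mathfrak r^jA_{\mathfrak r}=\prod_SA_S/\mathfrak r^jA_S$. Therefore
$$\operatorname{ord}_{\mathfrak r}f=\sum_S[\kappa(S):\kappa(\mathfrak r)]\,e(\mathfrak rA_S,A_S)\ \ge\ \sum_Se(A_S).\tag{2}$$
For $\mathfrak r=\mathfrak m$, the equality in (2) gives $\operatorname{ord}_{\mathfrak m}f=e(A)$, because $\mathfrak mA$ is a reduction of $\mathfrak n$.

Let $\mathfrak p,\mathfrak q$ be the contractions of $P,Q$ to $R$. Then $\dim R/\mathfrak p+\dim R/\mathfrak q>d$.

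*Case 1: some prime $\mathfrak r\ne\mathfrak m$ contains $\mathfrak p+\mathfrak q$.* Going-up gives primes $P_1\supseteq P$ and $Q_1\supseteq Q$ lying over $\mathfrak r$. They are distinct, because $\sqrt{P+Q}=\mathfrak n$. By (M1) and (2),
$$e(A)=\operatorname{ord}_{\mathfrak m}f\ge\operatorname{ord}_{\mathfrak r}f\ge e(A_{P_1})+e(A_{Q_1})\ge e(A_P)+e(A_Q).$$

*Case 2: $\sqrt{\mathfrak p+\mathfrak q}=\mathfrak m$.* The uniformizer of $V$ cannot lie in both $\mathfrak p$ and $\mathfrak q$. If it did, the $d$ elements $X_i\otimes1-1\otimes X_i$ would generate an ideal primary to the maximal ideal of $(R/\mathfrak p)\widehat\otimes_k(R/\mathfrak q)$. By (M3), that ring has dimension greater than $d$.

So $V$ is a $p$-ring, and by symmetry we may assume that $p\notin\mathfrak q$. Embed $V$ in $W(\bar k)$ [Mat, 29.1, 29.2]. The map $R\to W(\bar k)[[X_1,\dots,X_d]]$ satisfies the hypotheses of (M4). It preserves $\operatorname{ord}_{\mathfrak m}f$ and does not decrease the orders of $f$ along the two primes. Proposition 5 and (2) now give
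$$e(A)=\operatorname{ord}_{\mathfrak m}f\ge\operatorname{ord}_{\mathfrak p}f+\operatorname{ord}_{\mathfrak q}f\ge e(A_P)+e(A_Q).\qquad∎$$

**Proof of Theorem A.** For (ID-1) and (ID-2), suppose that $\dim A/P+\dim A/Q>\dim A$. Apply (M4) to $A\to\widehat A$. Since $\widehat A$ is equidimensional, Theorem B gives
$$e(A)\ge e(\widehat A_{P'})+e(\widehat A_{Q'}).$$
If $A/P$ is analytically unramified, the right side is at least $e(A_P)+1$. This proves (ID-1). If $A/Q$ is also analytically unramified, the right side equals $e(A_P)+e(A_Q)$. This proves (ID-2).

For (SP-2), we may assume by (M4) that $R$ is complete. Let $0\ne f\in\mathfrak p^{(m)}\cap\mathfrak q^{(n)}$. The ring $R/(f)$ is equidimensional of dimension $\dim R-1$. So Theorem B applies to it and to the primes $\mathfrak p/(f)$ and $\mathfrak q/(f)$. It gives
$$\operatorname{ord}_{\mathfrak m}f\ge\operatorname{ord}_{\mathfrak p}f+\operatorname{ord}_{\mathfrak q}f\ge m+n.$$
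This is (SP-2), and (SP-1) is the case $n=1$. ∎

All the conditions of the Equivalence Theorem therefore hold, and in particular they are equivalent.
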